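# Birch's theorem over every global function field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Birch's asymptotic formula for systems of forms of degree $d$ in many variables over an arbitrary global function field. There is no restriction on the characteristic or on the constant field. Weak approximation and Manin's asymptotic follow for smooth complete intersections of such forms. Weyl differencing, which fails in characteristic $p\le d$, is replaced by a many-variable version of the dilated shifts of Lê, Liu and Wooley. We also prove that every smooth hypersurface of degree $d$ in $\mathbb P^N$ with $N>2d(d-1)$ is separably rationally connected, in every characteristic.

## 1. Introduction

### Previous work

Birch [Bir] obtained the expected asymptotic for the integer zeros of a nonsingular form of degree $d$ in $n>(d-1)2^d$ variables. Lee [Lee] proved the analogue over $\mathbb F_q(t)$ in characteristic $p>d$. Hase-Liu [HL] recently showed, again over $\mathbb F_q(t)$ with $p>d$, that it suffices to have
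$$n\,(1-2\log_q(d-1))>2d(d-1).\tag{1}$$

When $p\le d$, Weyl differencing can annihilate a nonsingular form. The circle method has then been available only for special equations, notably diagonal ones [LW, GH]. Even for cubic hypersurfaces, the general weak approximation theorems assume $p>3$ over $\mathbb F_q(t)$ [BV], and $p>5$ over arbitrary global function fields [TZ].

A similar barrier occurs in geometry. It is an open question whether every smooth Fano hypersurface is separably rationally connected. This is known for general ones [Zhu]. Results for all smooth hypersurfaces need $p$ to be at least about $d$ [STZ, BMR], except in degree at most three and for quartics in $\mathbb P^N$ with $N\ge12$ [BMR]. Browning and Sawin [BS] proved that the spaces of rational curves are irreducible of the expected dimension when $N$ is exponentially large in $d$ and the characteristic is $0$ or exceeds $d$.

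### Results

Let $K$ be the function field of a smooth projective geometrically connected curve $C$ of genus $g$ over $\mathbb F_q$, of characteristic $p$. For a divisor $D$ put $L(D)=\{x\in K:\operatorname{div}x+D\ge0\}$. At a place $v$, write $O_v$ for the completed local ring, $\pi_v$ for a uniformizer, and $q_v=q^{\deg v}$.

Let $F=(F_1,\dots,F_R)$ be forms of degree $d\ge2$ in $K[x_1,\dots,x_n]$, and put
$$\nu=n-\max_{0\ne a\in\overline K^R}\dim\Big\{x\in\overline K^n:\sum_j a_j\nabla F_j(x)=0\Big\}.$$
If $F$ defines a smooth complete intersection, each of these cones meets $\{F=0\}$ only at the origin, so $\nu\ge n-R$. If also $p\nmid d$, Euler's identity gives $\nu\ge n-R+1$.

Fix an effective divisor $\mathfrak m=\sum\mathfrak m_v v$ and cosets $U_v=\xi_v+\pi_v^{\mathfrak m_v}O_v^n\subset O_v^n$. For $D$ with support disjoint from that of $\mathfrak m$, let
$$N(D)=\#\{x\in L(D)^n:F(x)=0,\ x\in U_v\text{ for all }v\in\operatorname{supp}\mathfrak m\}.$$
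With $\operatorname{vol}(O_v^n)=1$, the local densities are
$$\sigma_v=\lim_{i\to\infty}q_v^{Ri}\operatorname{vol}\{x\in U_v:F(x)\in\pi_v^iO_v^R\}.$$
Put $\theta=2\log_q(d-1)$ if $p\nmid d$, and $\theta=5\log_q(d+3)$ if $p\mid d$.

**Theorem 1.** *Suppose that either*

* *(A) $\nu>R^2d^{3d+3}$, or*
* *(B) $(1-\theta)\,\nu>2R(2R-1)d(d-1)$.*

*Then the limits $\sigma_v$ exist and their product converges absolutely. There is $\delta>0$ such that, uniformly for $D$ of degree $e\to\infty$,*
$$N(D)=q^{(n-Rd)e+(n-R)(1-g)}\Big(\prod_v\sigma_v+O(q^{-\delta e})\Big).$$

**Corollary 2.** *Suppose in addition that $F$ defines a smooth complete intersection $X\subset\mathbb P^{n-1}$. Then $X(K)$ is nonempty and dense in $\prod_vX(K_v)$. The number of points of $X(K)$ of height $\prod_v\max_i|x_i|_v=q^e$ is asymptotic to*
$$\frac{\#\mathrm{Pic}^0(C)\;q^{(n-R)(1-g)}\prod_v\sigma_v}{(q-1)\,\zeta_K(n-Rd)}\;q^{(n-Rd)e},$$
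*where the $\sigma_v$ are formed with $\mathfrak m=0$. The leading constant is positive.*

**Theorem 3.** *Let $X\subset\mathbb P^{n-1}$ be a smooth complete intersection of $R$ hypersurfaces of degree $d\ge2$ over any algebraically closed field, with*
$$n>2R(2R-1)d(d-1)+R.$$
*For $e\ge e_0(n,d,R)$, the scheme $\operatorname{Mor}_e(\mathbb P^1,X)$ is integral and normal of the expected dimension $(n-Rd)e+\dim X$, and its general member is very free. In particular, $X$ is separably rationally connected.*

Condition (A) places no restriction on $K$. To my knowledge, no bound on $n$ was previously known to suffice for all smooth hypersurfaces of a given degree $d\ge3$ when $p\le d$.

For smooth hypersurfaces, (B) extends the exact range (1) to all curves $C$ and all $p\nmid d$. In every characteristic it shows that $n>4d(d-1)+1$ suffices once $q\ge(d+3)^{10}$. Thus for each $d$ the large bound (A) is needed for only finitely many $q$. Where Lee's theorem applies, his bound is smaller than (A).

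Theorem 3 treats every degree in every characteristic, but it does not cover the whole Fano range. Some lower bound on $e$ is necessary; see [Ch].

### The method

Lê, Liu and Wooley [LLW, §§3–4] estimate one-variable Weyl sums in small characteristic without Weyl differencing. They shift the variable by a product $lw$, as in Vinogradov's method. A coefficient whose exponent is maximal survives the translation, and the dilation by $l$ distinguishes it from the other coefficients. They then induct downwards through the exponents.

Their large sieve step gives a small power saving, whereas Birch's theorem needs a saving proportional to $n$. We therefore apply dilated shifts to a bounded number of copies of the whole sum. The dilations are chosen so that a maximal unwanted term cancels while the gradient term survives. Downward induction makes the phase linear in half of its variables. A second round of dilated shifts enlarges the constant field until Bézout's theorem gives a saving. The loss in the exponent depends only on $d$.

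Controlling minor arcs by critical loci goes back to Pugin, and was developed by Sawin [Saw] and Hase-Liu [HL]. I use their description of the arcs by supporting divisors. For $R=1$, $C=\mathbb P^1$ and $p>d$, Proposition 5 below is due to Hase-Liu, with a different proof.

Throughout, $\mathbb E$ denotes an average, and
$$b=d-1,\qquad \kappa=\frac R{2R-1},\qquad \eta=\frac{\nu}{(2R-1)b}.$$
We fix $B\ge0$ such that all coefficients of $F$ lie in $L(B)$.

## 2. Heights and critical loci

In this section the constant field $k$ is finite or algebraically closed.

Let $\alpha=(\alpha_1,\dots,\alpha_R)$ be $k$-linear functionals on $L(E)$. An effective divisor $Z$ *supports* $\alpha$ if every $\alpha_j$ vanishes on $L(E-Z)$. Let $\operatorname{ht}_E(\alpha)$ be the least degree of such a divisor.

**Lemma 4.** *If $Z,Z'$ support $\alpha$ and $\deg Z+\deg Z'\le\deg E-2g+1$, then $\min(Z,Z')$ supports $\alpha$.*

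*Proof.* We have $H^1(C,\mathcal O(E-\max(Z,Z')))=0$. Hence $L(E-Z)+L(E-Z')=L(E-\min(Z,Z'))$. ∎

So if $\operatorname{ht}_E(\alpha)\le m$ and $2m\le\deg E-2g+1$, the supports of degree at most $m$ have a least element $Z(\alpha)$. The least support over $\overline k$ is Galois-stable. For such $m$, the condition $\operatorname{ht}_E(\alpha)\le m$ is therefore unchanged on passing to $\overline k$.

Suppose the $\alpha_j$ are extended linearly to $K$. For $a\in K^\times$ put $(a\alpha_j)(x)=\alpha_j(ax)$. Then
$$\operatorname{ht}_{E-E_0}(a\alpha)\ge\operatorname{ht}_E(\alpha)-O_{a,E_0}(1).\tag{2}$$
Indeed, if $Z$ supports $a\alpha$ on $L(E-E_0)$, then $Z+\max(0,E_0+\operatorname{div}a)$ supports $\alpha$ on $L(E)$.

For $E=bD+D'+B$, consider the closed cone
$$\Sigma(\alpha;D,D')=\Big\{x\in L(D)^n\otimes\overline k:\ \sum_j\alpha_j\big(h\,\partial_iF_j(x)\big)=0\ \text{ for all }i\text{ and all }h\in L(D')\Big\}.$$

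**Proposition 5.** *If $\deg D,\deg D'\ge e-c$ and $\operatorname{ht}_E(\alpha)\ge\kappa e-c$, then*
$$\operatorname{codim}\Sigma(\alpha;D,D')\ge\eta e-O(1).$$
*The constant depends only on $c,n,d,R,g$ and $\deg B$.*

*Proof.* We may assume that $e$ is large. Since $\deg E\ge2(e-c)$ and $\kappa\le1$, we may pass to $\overline k$ after increasing $c$. Choose an integer $M=e/((2R-1)b)-O(1)$ such that, with $\mu=bM+\deg B$ and $m=R\mu$,
$$0\le M\le\deg D,\qquad m<\operatorname{ht}_E(\alpha),\qquad(2R-1)\mu+b+2g\le\deg D'.$$

*Step 1: there is $T\ge0$ of degree $\deg D-M$ with $\operatorname{ht}_{E-bT}(\alpha)>m$.*

Start from $T=0$ and add one point at a time. Suppose that $T$ satisfies the height inequality and $\deg T<\deg D-M$. Then
$$\deg(E-bT)\ge\mu+b+\deg D'\ge2(m+b)+2g.$$
Suppose no point can be added. Then for each point $P$ there is $Z_P\ge0$ of degree at most $m$ such that $Z_P+bP$ supports $\alpha$ on $L(E-bT)$. Fix $P$, and choose $P'$ not occurring in $Z_P+bP$. By Lemma 4, the divisor
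$$\min(Z_P+bP,\ Z_{P'}+bP')\le Z_{P'}$$
also supports $\alpha$ on $L(E-bT)$. This contradicts the height inequality.

*Step 2: a linear relation.* This is the determinant argument of [Die, Sch]. Put $A=b(D-T)+B$, so that $\deg A=\mu$ and $E-bT=A+D'$. Let
$$\Lambda=\Big\{u\in L(A)^R:\sum_j\alpha_j(hu_j)=0\text{ for all }h\in L(D')\Big\}.$$
Suppose that $R$ vectors of $\Lambda$ form a matrix with determinant $\Delta\ne0$. Its cofactors lie in $L((R-1)A)$. Take $h\in L(D'-(R-1)A)$, apply the defining relations to $h$ times the cofactors, and add. This gives $\alpha_j(h\Delta)=0$ for every $j$. But
$$\Delta\cdot L(D'-(R-1)A)=L(A+D'-Z),\qquad Z=RA+\operatorname{div}\Delta\ge0,$$
and $\deg Z=m$. This contradicts Step 1. Hence some nonzero $a\in K^R$ satisfies $a\cdot u=0$ for all $u\in\Lambda$.

*Step 3: a subspace missing the cone.* The cone $Y=\{\sum a_j\nabla F_j=0\}\subset\overline K^n$ has dimension at most $n-\nu$. As $k$ is infinite, there is a $\nu$-dimensional subspace $W\subset k^n$ with $(W\otimes\overline K)\cap Y=\{0\}$.

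Let $x\in L(D-T)\otimes W$ lie in $\Sigma(\alpha;D,D')$. Then $(\partial_iF_j(x))_j\in\Lambda$ for every $i$. Thus $x\in Y$, and so $x=0$. The cone $\Sigma(\alpha;D,D')$ therefore meets a linear space of dimension at least $\nu(M+1-g)=\eta e-O(1)$ only at the origin. ∎

We use a standard elementary bound: a closed subset of $\mathbb A^N$ over $\overline{\mathbb F}_Q$, of pure dimension $r$ and degree $\Delta$, has at most $\Delta Q^r$ points in $\mathbb F_Q^N$. If $Y$ has codimension at least $w$ and is defined by equations of degree at most $b$, it follows that
$$\#Y(\mathbb F_Q)\le(b/Q)^wQ^N.\tag{3}$$
To see this, apply Bézout's theorem to $w$ general linear combinations of the equations.

## 3. A Weyl inequality in every characteristic

In §§3–5, $k=\mathbb F_q$ and $\psi$ is a nontrivial additive character of $k$. Put $e=\deg D$ and $E=dD+B$. For $x_0\in L(D)^n$, let
$$T(\alpha)=\mathbb E_{x\in L(D-\mathfrak m)^n}\ \psi\Big(\sum_j\alpha_j(F_j(x_0+x))\Big).$$
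Implied constants never depend on $D$, $x_0$ or $\alpha$. Define
$$\Gamma=\prod_{j=2}^d\gamma_j,\qquad\gamma_j=\begin{cases}2^{d-j+1}&\text{if $j$ is a power of $p$},\\2j(j+1)&\text{otherwise.}\end{cases}$$

**Proposition 6.** *Fix $c$. If $\operatorname{ht}_E(\alpha)\ge\kappa e-c$, then $|T(\alpha)|\ll q^{-\eta e/(b2^b\Gamma)}$.*

The rest of this section proves the proposition. Fix a nonconstant $t\in K$.

### 3.1. The dilations

**Lemma 7.** *Suppose that $j\ge2$ is not a power of $p$, and let $s=j(j+1)$. There are $l_1,\dots,l_{2s}\in\mathbb F_p[t]$ with*
$$\sum_m(-1)^ml_m^j=0,\qquad\sum_m(-1)^ml_m\ne0.$$

*Proof.* Let $I=\{1\le i\le j:p\nmid i\}$. We use Vinogradov's mean value theorem over $\mathbb F_p[t]$ ([KLZ, Theorem 1.1], as stated in [LLW, Theorem 2.5]). For $s\ge|I|(\max I+1)$, it says that the system
$$\sum_{m=1}^{2s}(-1)^ml_m^i=0\qquad(i\in I)$$
has $O\big(p^{N(2s-\sum_{i\in I}i+\varepsilon)}\big)$ solutions with all $\deg l_m<N$. By Cauchy–Schwarz, the same bound holds with arbitrary right-hand sides.

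Write $j=p^aj_0$ with $1<j_0\in I$. For each $i\ne1,j_0$, sum over the at most $p^{iN}$ possible right-hand sides. It follows that the two equations with $i=1$ and $i=j_0$ have $O(p^{N(2s-j_0-1+\varepsilon)})$ common solutions.

By Cauchy–Schwarz, the equation with $i=j_0$ alone has at least $p^{N(2s-j_0)}$ solutions. For large $N$, one of them fails the linear equation. Raising the equation of degree $j_0$ to the power $p^a$ finishes the proof. ∎

### 3.2. Notation

Let $\Omega=\operatorname{Hom}_k(K,k)$. This is a $K$-vector space under $(a\lambda)(x)=\lambda(ax)$, and it has the additive character $\chi(\lambda)=\psi(\lambda(1))$. We use formal polynomials with coefficients in $\Omega$, that is, elements of $\Omega[x]=\Omega\otimes_KK[x]$.

Extend each $\alpha_j$ to $K$ and put $\Phi=\sum_j\alpha_jF_j\in\Omega[x]$. Then $T(\alpha)=\mathbb E_x\,\chi(\Phi(x_0+x))$.

Call a divisor *near* if it equals $D-D_0$ with $D_0\ge0$ independent of $D$, $x_0$ and $\alpha$. Given a near divisor $D_1$ and finitely many fixed $a\in K$, there is a near $D_2\le D_1$ with $aL(D_2)\subset L(D_1)$ for each of them.

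For $P\in\Omega[y,z]$, where $y$ and $z$ are $n$-tuples of variables, put
$$\operatorname{bias}_{D_1}(P)=\big|\mathbb E_{y,z\in L(D_1)^n}\,\chi(P(y,z))\big|.$$
For a tuple $G$ of polynomials over $\Omega$ in $N$ variables, let $\operatorname{dens}_{D_1}(G)$ be the proportion of $y\in L(D_1)^N$ for which every component of $G(y)$ vanishes on $L(D_1)$.

### 3.3. Making the phase linear

**Lemma 8.** *There are a near divisor $D_1$, a nonzero $a\in\mathbb F_p[t]$ depending only on $p$ and $d$, and $G\in\Omega[y]^n$ such that*
$$G=a\nabla\Phi+(\text{terms of degree}<b),\qquad|T(\alpha)|^\Gamma\le\operatorname{dens}_{D_1}(G).$$

*Proof.* Call $P\in\Omega[y,z]$ *admissible* if it has total degree at most $d$ and its part of bidegree $(d-1,1)$ is $a\,z\cdot\nabla\Phi(y)$, with $a$ as in the statement. The polynomial $\Phi(x_0+y+z)$ is admissible, and its bias on $D-\mathfrak m$ is $|T(\alpha)|$.

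Let $P$ be admissible of $z$-degree at most $j$, where $j\ge2$. Let $P_j$ be its part of $z$-degree $j$, and let $D_1$ be near. We use two operations. In each, $D_2\le D_1$ is a near divisor such that the dilations map $L(D_2)$ into $L(D_1)$.

*Operation I.* Suppose that $j$ is not a power of $p$. With $l_m$ as in Lemma 7, put
$$P'(y,z)=\sum_{m=1}^{2s}(-1)^mP(y_0+y,\ z_m+l_mz).$$
Hölder's inequality and translation invariance give
$$\operatorname{bias}_{D_1}(P)^{2s}\le\mathbb E_{y\in L(D_1)^n}\big|\mathbb E_{z\in L(D_1)^n}\chi(P(y,z))\big|^{2s}=\mathbb E_{y_0,z_m\in L(D_1)^n}\ \mathbb E_{y,z\in L(D_2)^n}\,\chi(P'(y,z)).$$
So some choice of the shifts $y_0,z_m$ has $\operatorname{bias}_{D_2}(P')\ge\operatorname{bias}_{D_1}(P)^{2s}$.

The part of $P'$ of $z$-degree $j$ is $\big(\sum(-1)^ml_m^j\big)P_j(y_0+y,z)=0$. Translations do not affect terms of total degree $d$. Hence the part of bidegree $(d-1,1)$ is multiplied by $\sum(-1)^ml_m\ne0$, and $P'$ is admissible.

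*Operation II.* Suppose that $P_j$ has $y$-degree at most $i$, where $0\le i\le d-j$. Put
$$P'(y,z)=P(y_1+t^jy,\ z_1+z)-P(y_2+y,\ z_2+t^iz).$$
For fixed $y,z\in L(D_2)^n$, the average of $\chi(P'(y,z))$ over $y_1,z_1,y_2,z_2\in L(D_1)^n$ is $\operatorname{bias}_{D_1}(P)^2$. So some choice of shifts has $\operatorname{bias}_{D_2}(P')\ge\operatorname{bias}_{D_1}(P)^2$.

The part of $P'$ of $z$-degree $j$ is
$$P_j(y_1+t^jy,z)-t^{ij}P_j(y_2+y,z),$$
in which the terms of $y$-degree $i$ cancel. The part of bidegree $(d-1,1)$ is multiplied by $t^{j(d-1)}-t^i\ne0$, so $P'$ is admissible. Applying this for $i=d-j,\dots,0$ removes the part of $z$-degree $j$.

Now treat $j=d,d-1,\dots,2$ in turn. Use Operation II when $j$ is a power of $p$, and Operation I otherwise. Stage $j$ raises the lower bound for the bias to the power $\gamma_j$. We end with an admissible polynomial $P_0(y)+z\cdot G(y)$ whose bias on some near $D_1$ is at least $|T(\alpha)|^\Gamma$.

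The average of $\chi(z\cdot G(y))$ over $z\in L(D_1)^n$ is $1$ if all components of $G(y)$ vanish on $L(D_1)$, and is $0$ otherwise. The lemma follows. ∎

### 3.4. Enlarging the constant field

The bound (3) is useless when $q\le b$, so we pass to a larger field. Choose $r\ge1$ with $Q=q^r\ge b^2$, and write $k'=\mathbb F_Q=k(\omega)$. Put
$$K'=K\otimes_kk',\qquad L'(\cdot)=L(\cdot)\otimes_kk',\qquad\Omega'=\Omega\otimes_kk'=\operatorname{Hom}_{k'}(K',k').$$
Extend the definition of $\operatorname{dens}_{D_1}$ to tuples $H$ of polynomials over $\Omega'$. The variables still range over $L(D_1)$, and the values are required to vanish on $L'(D_1)$.

Fix scalars $a_1,\dots,a_s\in K'$ and $K$-linear maps $A_1,\dots,A_s:K^{N'}\to K^N$. For $H$ in $N$ variables and $D_1$ near, there are a near $D_2$ and shifts $x_m\in L(D_1)^N$ such that
$$\operatorname{dens}_{D_2}\Big(\sum_{m=1}^sa_mH(x_m+A_m\mathbf y)\Big)\ge\operatorname{dens}_{D_1}(H)^s.\tag{4}$$

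To prove this, choose $D_2$ with $A_mL(D_2)^{N'}\subset L(D_1)^N$ and $a_mL'(D_2)\subset L'(D_1)$. Choose the $x_m$ independently and uniformly. For each $\mathbf y\in L(D_2)^{N'}$, all the $H(x_m+A_m\mathbf y)$ vanish on $L'(D_1)$ with probability $\operatorname{dens}_{D_1}(H)^s$. In that event the sum in (4) vanishes on $L'(D_2)$. Averaging over $\mathbf y$ proves (4).

Let $\mathbf y=(y_0,\dots,y_{r-1})$ consist of $r$ blocks of $n$ variables, and put $Y=\sum_i\omega^iy_i$. Take $s=(r-1)b+1$. By Lagrange interpolation there are $a_m\in K'$ with
$$\sum_{m=1}^sa_m\varphi(t^m)=\varphi(\omega)\qquad\text{for every polynomial $\varphi$ of degree}<s.$$
Apply (4) to the tuple $G$ of Lemma 8, with $A_m\mathbf y=\sum_it^{mi}y_i$. Since $\nabla\Phi(\sum_i u^iy_i)$ has degree less than $s$ in $u$, the resulting tuple is
$$a\nabla\Phi(Y)+(\text{terms of degree}<b\text{ in }\mathbf y).$$

The lower terms need not be polynomials in $Y$, so we remove them one degree at a time. Suppose that
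$$H(\mathbf y)=H_0(Y)+J(\mathbf y),\qquad H_0=a'\nabla\Phi+(\text{terms of degree}<b),\qquad\deg J\le i,$$
where $1\le i<b$ and $0\ne a'\in\mathbb F_p[t]$. Use (4) with two terms to replace $H$ by
$$H(x_1+t\mathbf y)-t^iH(x_2+\mathbf y).$$
The contribution of $H_0$ is again a polynomial in $Y$, with $a'$ multiplied by $t^b-t^i\ne0$. The contribution of $J$ has degree less than $i$. After $b-1$ steps $J$ is constant, and we absorb it into $H_0$.

The map $\mathbf y\mapsto Y$ is a bijection $L(D_3)^{rn}\to L'(D_3)^n$ for every divisor $D_3$. We have therefore found a near $D_3$ and a fixed $a'\ne0$ such that
$$|T(\alpha)|^{\Gamma s2^{b-1}}\le\frac{\#\{Y\in L'(D_3)^n:H_0(Y)\text{ vanishes on }L'(D_3)\}}{\#L'(D_3)^n}.\tag{5}$$

The conditions in (5) are polynomial equations over $k'$, of degree at most $b$, in the $k'$-coordinates of $Y$. Their parts of degree $b$ define $\Sigma(a'\alpha;D_3,D_3)$. By (2) and Proposition 5, this cone has codimension $w\ge\eta e-O(1)$. The inhomogeneous equations also define a variety of codimension at least $w$, as one sees by intersecting its projective closure with the hyperplane at infinity.

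By (3), the right side of (5) is at most $(b/Q)^w\le q^{-rw/2}$. Since $s\le rb$, we obtain $|T(\alpha)|\le q^{-w/(b2^b\Gamma)}$. This proves Proposition 6. ∎

## 4. Large constant fields

This section is needed only for condition (B).

**Lemma 9.** *Suppose $\theta<1$. Let $f\in\mathbb F_q[x_1,\dots,x_N]$ have degree at most $d$, with degree $d$ part $f_d$. If $\{\nabla f_d=0\}$ has codimension $w$, then*
$$\Big|\sum_{\lambda\in\mathbb F_q^\times}\mathbb E_{x\in\mathbb F_q^N}\,\psi(\lambda f(x))\Big|\ll_{d,q}q^{-(1-\theta)w/2}.$$

*Proof.* We may assume that $w$ is large. If $p\nmid d$, then $q>b^2$, and the lemma follows from
$$|\mathbb E_x\,\psi(f(x))|\le(1-b/\sqrt q)^{-1}(b/\sqrt q)^w.$$
This is [HL, Theorem 7], deduced there from work of Katz and of Wan and Zhang.

For $p\mid d$ we use the explicit Hooley–Katz estimate of Ghorpade and Lachaud [GL, Theorem 6.1]. If $V\subset\mathbb P^M$ is a hypersurface of degree $d$ over $\mathbb F_q$ with $\dim\operatorname{Sing}V\le s\le M-3$, where $\dim\emptyset=-1$, then
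$$\#V(\mathbb F_q)-\#\mathbb P^{M-1}(\mathbb F_q)\ll_d(d+3)^Mq^{(M+s)/2}.\tag{6}$$
We first reduce the number of variables, using the following fact.

$(*)$ *Let $Y\subset\mathbb A^N$ be a closed cone over $\overline{\mathbb F}_q$ of pure dimension $r$ and degree at most $\Delta$. Some $\mathbb F_q$-rational subspace $W$ of codimension at most $r+\log_q\Delta$ meets $Y$ only at the origin.*

Indeed, take $W$ maximal among rational subspaces meeting $Y$ only at the origin. The image of $Y$ in $\mathbb A^N/W$ is a closed cone of pure dimension $r$ and degree at most $\Delta$. By maximality it contains every rational point, so $q^{\operatorname{codim}W}\le\Delta q^r$.

Put $\tau=\log_qb$. The cone $\{\nabla f_d=0\}$ lies in a cone of pure codimension $w$ and degree at most $b^w$. By $(*)$, there is a rational subspace $W_1$ of dimension $u=\lceil(1-\tau)w\rceil$ on which $\nabla f_d$ has no nonzero geometric zero. The image $\nabla f_d(W_1)$ is then a closed cone in the dual space, of dimension $u$ and degree at most $b^u$.

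By $(*)$ again, this image meets $W_2^\perp$ only at the origin for some rational $W_2$ of dimension at most $(1+\tau)u$. Put $W=W_1+W_2$ and $M=\dim W$. Then $M\le(2+\tau)u\le2w+3$. The critical locus of $f_d|_W$ meets $W_1$ only at the origin, so it has codimension at least $u$ in $W$.

On each coset of $W$, apply (6) to the projective closure of $\{f=0\}$ and to its section at infinity. Their singular loci have dimensions at most $M-u$ and $M-u-1$. Thus $f$ has $q^{M-1}+O((d+3)^Mq^{M-u/2})$ zeros on the coset. By orthogonality, the sum in the lemma is
$$\ll(d+3)^{2w}q^{-(1-\tau)w/2}\le q^{-(1-\theta)w/2}.\qquad∎$$

## 5. Proofs of Theorem 1 and Corollary 2

Let $e$ be large. The elements of $L(D)^n$ satisfying the congruence conditions form a coset $x_0+L(D-\mathfrak m)^n$. Put $S(\alpha)=q^{-n\deg\mathfrak m}T(\alpha)$. Orthogonality and Riemann–Roch give
$$N(D)=q^{(n-Rd)e+(n-R)(1-g)-R\deg B}\sum_{\alpha\in(L(E)^*)^R}S(\alpha).\tag{7}$$
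Put $m_e=\lfloor\kappa e\rfloor-\deg\mathfrak m-2g$.

**Minor arcs.** We claim that for some $\delta>0$,
$$\Big|\sum_{\lambda\in\mathbb F_q^\times}S(\lambda\alpha)\Big|\ll q^{-(Rd+\delta)e}\qquad\text{whenever }\operatorname{ht}_E(\alpha)\ge m_e.\tag{8}$$

Under (B), apply Lemma 9 to the phase of $T(\alpha)$. The critical locus of its degree $d$ part is $\Sigma(\alpha;D-\mathfrak m,D-\mathfrak m)$. This has codimension at least $\eta e-O(1)$ by (2) and Proposition 5. Condition (B) says exactly that $(1-\theta)\eta/2>Rd$.

Under (A), apply Proposition 6. We need $\nu>R(2R-1)d\,b^22^b\Gamma$. At most $\log_2d$ integers in $[2,d]$ are powers of $p$, so
$$\Gamma\le d^{d-1}\prod_{j=2}^d2j(j+1)=d^{d-1}2^{d-2}(d+1)(d!)^2.$$
Using $d!\le2(d/2)^d$ and $b^2(d+1)\le d^3$, we get $R(2R-1)d\,b^22^b\Gamma\le R^2d^{3d+3}$. This proves (8).

There are $O(q^{Rde})$ tuples $\alpha$, and supports are invariant under $\mathbb F_q^\times$. So the tuples of height greater than $m_e$ contribute $O(q^{-\delta e})$ to the sum in (7).

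**Major arcs.** For $i\ge0$ put
$$\rho_v(i)=q_v^{Ri}\operatorname{vol}\{x\in U_v:F(x)\in\pi_v^{i-B_v}O_v^R\},$$
and put $\rho_v(-1)=0$. For $Z\ge0$ let
$$\mathcal A(Z)=\prod_v\big(\rho_v(Z_v)-\rho_v(Z_v-1)\big).$$
These quantities do not depend on $D$. Note that $\rho_v(0)=\operatorname{vol}U_v$ is positive, and equals $1$ outside $\mathfrak m$.

Let $\deg Z\le m_e$. The tuples supported by $Z$ form the dual of $(L(E)/L(E-Z))^R$, which has $q^{R\deg Z}$ elements. The sum of $S(\alpha)$ over them is therefore $q^{R\deg Z}$ times the proportion of $x\in L(D)^n$ that satisfy the congruences and have $F(x)\in L(E-Z)^R$.

By homogeneity, the last condition at $v$ reads $F(\pi_v^{D_v}x)\in\pi_v^{Z_v-B_v}O_v^R$. It depends only on $\pi_v^{D_v}x$ modulo $\pi_v^{Z_v}$. By Riemann–Roch, the map $x\mapsto(\pi_v^{D_v}x)_v$ sends $L(D)$ onto $\prod_vO_v/\pi_v^{Z_v+\mathfrak m_v}$. Hence
$$\sum_{\alpha\text{ supported by }Z}S(\alpha)=\prod_v\rho_v(Z_v)=\sum_{0\le Z'\le Z}\mathcal A(Z').$$
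By Lemma 4, $Z$ supports $\alpha$ exactly when $\operatorname{ht}_E(\alpha)\le m_e$ and $Z(\alpha)\le Z$. Möbius inversion gives
$$\mathcal A(Z)=\sum_{Z(\alpha)=Z}S(\alpha)\qquad(\deg Z\le m_e).\tag{9}$$

**Convergence.** Since $\kappa\le1$, each large integer $m$ equals $m_{e'}$ for some $e'\ge m/\kappa$. There are divisors of every degree with support disjoint from $\mathfrak m$, so we may apply (8) and (9) in degree $e'$. There are $O(q^m)$ effective divisors of degree $m$, each supporting $q^{Rm}$ tuples. Thus
$$\sum_{\deg Z=m}|\mathcal A(Z)|\ll q^{(R+1)m-(Rd+\delta)m/\kappa}\le q^{-\delta m},$$
because $Rd/\kappa=(2R-1)d\ge R+1$.

So $\sum_Z\mathcal A(Z)$ converges absolutely. It factors as the absolutely convergent product
$$\prod_v\lim_{i\to\infty}\rho_v(i)=q^{R\deg B}\prod_v\sigma_v.$$
As $\kappa>1/2$, the terms with $\deg Z>m_e$ contribute $O(q^{-\delta e/2})$. Together with (7), (9) and the minor arc bound, this proves Theorem 1. ∎

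**Proof of Corollary 2.** Either hypothesis implies $n>Rd^2$. Hence $X(K)\ne\emptyset$ by the Tsen–Lang–Nagata theorem.

Given points of $X(K_v)$ at finitely many places, lift them to nonzero $\xi_v\in O_v^n$. Let $\mathfrak m$ be supported at those places, with large multiplicities. Every $U_v$ then contains a nonsingular zero of $F$; at the remaining places, scale a $K$-point. The implicit function theorem gives $\sigma_v>0$ for all $v$, so $\prod_v\sigma_v>0$. Theorem 1 now supplies a $K$-point close to the given local points.

For the count, take $\mathfrak m=0$. A nonzero $x\in K^n$ has height $q^{\deg D}$, where $D$ is the least divisor with $x\in L(D)^n$. With $\mu$ the Möbius function on divisors, the number of points of height $q^e$ is
$$\frac1{q-1}\sum_{[D]\in\operatorname{Pic}^e(C)}\ \sum_{Z\ge0,\ \deg Z\le e}\mu(Z)\big(N(D-Z)-1\big).$$
Insert Theorem 1, and use $n-Rd\ge2$ and $\sum_Z\mu(Z)q^{-s\deg Z}=\zeta_K(s)^{-1}$. ∎

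## 6. Proof of Theorem 3

Let $k$ be the ground field. Take $K=k(t)$ and $B=0$, and write $V_e=L(e\infty)=H^0(\mathbb P^1,\mathcal O(e))$. Since $\nu\ge n-R$, the hypothesis gives $\eta>2Rd$. It also gives $n-Rd\ge3$.

Let $M_e\subset V_e^n$ be the affine cone defined by the $R(de+1)$ coefficients of $F(x)$. Each of its components has dimension at least
$$\mu_e=(n-Rd)e+n-R.$$
Let $M_e^\circ$ be the open subscheme of tuples with no common zero on $\mathbb P^1$. It is a $\mathbb G_m$-torsor over $\operatorname{Mor}_e(\mathbb P^1,X)$.

For $x\in M_e^\circ$, smoothness of $X$ makes the Jacobian $J_x:\mathcal O(e)^n\to\mathcal O(de)^R$ a surjection of sheaves. Its kernel $\mathcal E$ fits into the Euler sequence
$$0\to\mathcal O\to\mathcal E\to x^*T_X\to0.$$
Call $x$ *good* if $H^1(\mathcal E(-2))=0$, and *bad* otherwise. A good $x$ has $H^1(x^*T_X(-2))=0$, so it is very free. It also has $H^1(\mathcal E)=0$, so $M_e$ is smooth of dimension $\mu_e$ at $x$.

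**The bad locus.** Let $e\ge2$ and let $x$ be bad. Then $J_x:V_{e-2}^n\to V_{de-2}^R$ is not surjective. Choose $\alpha\ne0$ annihilating its image, so that $x\in\Sigma(\alpha;e\infty,(e-2)\infty)$.

Every such $\alpha$ has height at least $e$. Indeed, if $\deg Z\le e-1$, then $V_{e-2}^n$ surjects onto the sections of $\mathcal O(e-2)^n$ over $Z$, and $J_x$ is surjective over $Z$. If $Z$ supported $\alpha$, we would get $\alpha=0$.

The tuples $\alpha$ lie in a space of dimension $R(de-1)$. Apply Proposition 5 to the fibres over $\alpha$ of the variety of such pairs $(\alpha,x)$. The bad locus has dimension at most
$$R(de-1)+n(e+1)-\eta e+O(1)=\mu_e-(\eta-2Rd)e+O(1).$$
This is at most $\mu_e-2$ for $e\ge e_1(n,d,R)$. In particular, $\dim M_e^\circ\le\mu_e$ for $e\ge e_1$.

**The boundary.** A nonzero point of $M_e\setminus M_e^\circ$ has the form $fx'$ with $f\in V_j$, $x'\in M_{e-j}^\circ$ and $1\le j\le e$. For given $j$, these points form a set of dimension at most $j+\dim M_{e-j}^\circ$.

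If $e-j\ge e_1$, this is at most $\mu_e-j(n-Rd-1)\le\mu_e-2$. Otherwise it is at most $e+ne_1$, which is also at most $\mu_e-2$ for large $e$.

**Conclusion.** For large $e$, every point of $M_e$ outside a set of dimension at most $\mu_e-2$ is good. Since $M_e$ contains the origin, it is a nonempty complete intersection of dimension $\mu_e$, regular in codimension one. It is normal by Serre's criterion. It is connected because it is a cone, and hence it is integral. Its general point is good, and therefore very free. The assertions about $\operatorname{Mor}_e(\mathbb P^1,X)$ follow, and a smooth projective variety carrying a very free rational curve is separably rationally connected. ∎
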